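\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\Tub}{\mathbf{Tub}}
\newcommand{\Tree}{\mathbf{Tree}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\RK}{\mathrm{R}_{\KK}}
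\newcommand{\op}{\mathrm{op}}

\title{The motivic little disks action on iterated $\PP^1$-loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $d\geq 2$, over any infinite field, every $d$-fold $\PP^1$-loop space is an algebra over an operad in motivic spaces whose terms are the ordered configuration schemes of $\A^d$. The structure maps are the Pontryagin--Thom collapse maps. This is the motivic form of the little disks action of J. M. Boardman, R. M. Vogt and J. P. May, and it requires neither stabilization nor completion. The operadic composition is first defined on punctured neighbourhoods of boundary strata built from Fulton--MacPherson spaces. We turn it into a map of motivic spaces by proving that an $\A^1$-connected space does not distinguish such a neighbourhood from the corresponding torus bundle. The complex and real realizations of the operad are the little $2d$-disks and the little $d$-disks operads. No such operad exists when $d=1$ or when the field is finite.
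\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field, $d$ a positive integer, and $Y$ a pointed object of the $\infty$-category $\HH(k)$ of motivic spaces of F. Morel and V. Voevodsky \cite{MV}. Denote by $T$ the motivic sphere $\A^d/(\A^d\setminus 0)\simeq(\PP^1)^{\wedge d}$, and by $\Omega_TY$ the space of pointed maps from $T$ to $Y$, the \textbf{$d$-fold $\PP^1$-loop space} of $Y$. For a finite set $I$, let $C_I\subset(\A^d)^I$ be the scheme of configurations of distinct points labelled by $I$. Collapsing the complement of a configuration gives operations
\begin{equation}\label{mu}
\mu_I: C_I\times(\Omega_TY)^I\longrightarrow\Omega_TY
\end{equation}
(definition \ref{collapse}). In topology, J. M. Boardman and R. M. Vogt \cite{BV} and J. P. May \cite{May} organized the analogous operations into an action of the little disks operad, on which the theory of iterated loop spaces rests.

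However, the composition of little disks is defined by inequalities, and has no evident meaning for schemes. J. Morava asked in \cite[Appendix]{Morava} whether this operad is defined over $\mathbb{Q}$, and G. Horel raised in \cite{Horel} the question of a model in motivic homotopy theory. Models are now known among logarithmic schemes \cite{Vai19,Vai21,DPP,BHK,Lin}. These do not provide composition maps between the motivic spaces $C_I$, and they leave open whether the operations \eqref{mu} are governed by an operad.

\smallskip

In this article we decide this question for every $k$ and every $d$. Operads and their algebras are understood in the homotopy coherent sense of subsection \ref{operads}.

\begin{thm}[Theorem \ref{existence}, Theorem \ref{action}, Theorem \ref{realization}, Proposition \ref{nogo}]\label{main}
Let $k$ be an infinite field and let $d\geq 2$.
\begin{itemize}
\item The schemes $C_I$, with the maps that relabel and forget points, are the terms of an operad $\E_d$ in $\HH(k)$, the \textbf{motivic little disks operad}.
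\item For every pointed motivic space $Y$, the space $\Omega_TY$ is an $\E_d$-algebra, functorially in $Y$, and its structure maps are the operations $\mu_I$.
\item If $k\subset\mathbb{C}$, the complex realization of $\E_d$ is the little $2d$-disks operad. If $k\subset\mathbb{R}$, its real realization is the little $d$-disks operad.
\end{itemize}
If $d=1$, or if $k$ is finite, the first assertion is false.
\end{thm}

\begin{rem}
Since $T\simeq S^d\wedge\Gm^{\wedge d}$, the topological little $d$-disks operad acts on $\Omega_TY$ for formal reasons. That action only involves the factor $S^d$, while the action of $\E_d$ involves the whole sphere. We do not prove a converse: nothing is claimed here about which $\E_d$-algebras are $\PP^1$-loop spaces.
\end{rem}

\subsection{The case of topological loop spaces}\;\smallskip

A little disk in $\mathbb{R}^m$ is an affine map $u\mapsto z+ru$, with $r>0$, from the unit disk to itself. An operation of the little $m$-disks operad is a family $(z_b,r_b)_{b\in I}$ of disjoint little disks. Substituting a second family $(w_p,s_p)_{p\in J}$ into the disk labelled $a$ replaces this disk by the disks
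\begin{equation}\label{comp}
z'_p=z_a+r_aw_p,\qquad r'_p=r_as_p\qquad(p\in J),
\end{equation}
and leaves the others unchanged. The bounds on the radii guarantee that the new centres are distinct. They also make the action on loop spaces strictly associative, since a loop can be supported in each disk.

\subsection{The case of $\PP^1$-loop spaces}\;\smallskip

Formula \eqref{comp} makes sense on the schemes $C_I\times\Gm^I$, but the new centres may then collide. They stay distinct if $r_a$ is infinitely small compared with the differences $z_a-z_b$. This condition describes a punctured neighbourhood of the zero section of a vector bundle over the Fulton--MacPherson space, and the associated torus bundle is $C_I\times\Gm^I$.

To get an operad, one would like to identify the punctured neighbourhood with the torus bundle. The simplest instance of such an identification is the statement that a nonzero tangent vector at a puncture of a curve can be used as a point of the curve. It holds in stable motivic homotopy theory. It fails in $\HH(k)$, where $\PP^1\setminus\{0,1,\infty\}$ has no other points than its rational points. We show that it becomes true again when it is tested on $\A^1$-connected spaces. For $k$ infinite and $d\geq2$ the schemes $C_I$ are $\A^1$-connected, so that the Yoneda lemma supplies the composition maps with all their coherences.

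\subsection{Content of the paper}\;\smallskip

In section \ref{punctured}, we compute the sections of a motivic space over the punctured neighbourhood of the zero section of a line, and we prove that an $\A^1$-connected space stays locally connected on the complement of a normal crossings divisor. In section \ref{tubes}, we introduce a category of \emph{tubes} and we attach motivic spaces to a class of them, functorially for maps that are only defined near the core of the tube (theorem \ref{contraction}).

In section \ref{operad}, we show that \eqref{comp} defines a strict operad of tubes. Its image in $\HH(k)$ has terms $C_I\times\Gm^I$, and $\E_d$ is the fibre over the radius $1$.

In section \ref{loops}, we construct the action. The cofibre of the map that forgets one point of a configuration is a family of wedges of copies of $T$. We show that composing on one side gives the inclusions of the summands, and that composing on the other side gives the collapse map (proposition \ref{leftright}). The coherence of the action then follows from that of the operad. Section \ref{realizations} identifies the realizations.

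\subsection{Remarks and relations with other works}\;\smallskip

The closest earlier constructions are the logarithmic ones. D. Vaintrob \cite{Vai19,Vai21} treats framed little $2$-disks, and C. Dupont, E. Panzer and B. Pym \cite{DPP} the unframed ones. O. Lindstr\"om \cite{Lin} treats even dimensions, and P. Boavida de Brito, G. Horel and D. Kosanovi\'c \cite{BHK} treat configuration categories. Our operad of tubes is a variant of these models, with Zariski neighbourhoods in place of log structures.

Stable versions of the comparison between a punctured neighbourhood and a torus bundle are due to M. Levine \cite{Levine} and J. Ayoub \cite{Ayoub}; see also \cite{DDO}. S. Tur-Dorvault \cite{TD} inverts such a comparison to attach functorial augmentations to tangential basepoints, and the functor of subsection \ref{conical} rests on the same device in the unstable category. The space of ways of adding one input to an operation, used in section \ref{loops}, appears in J. Lurie's coherent operads \cite[Section 3.3.1]{HA} and in B. To\"en's brane actions \cite{Toen}.

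Infinite $\PP^1$-loop spaces have been described by other means, using Voevodsky's framed correspondences \cite{GP,EHKSY}. These allow points to collide, whereas we keep them distinct and keep $d$ finite.

\subsection*{Notations and conventions}

Schemes are separated and of finite type over $k$, except for the essentially smooth schemes on which we take stalks. A presheaf is evaluated on an essentially smooth scheme by the usual filtered colimit. A \emph{local scheme} is the henselization of a smooth $k$-scheme at a point. All the strata of a simple normal crossings divisor are required to be smooth over $k$. \textbf{The field $k$ is infinite}, except in proposition \ref{nogo}.

For $\infty$-categories we follow \cite{HTT,HA}, and $\Spc$ is the $\infty$-category of spaces. We use the same letter for a smooth scheme and for its image in $\HH(k)$. A \emph{pair} $(B,A)$ is any map $A\to B$, and $B/A$ is the pointed object $B\sqcup_A*$. If $B$ lies over $Q$, we write $(B/A)_Q=B\sqcup_AQ$, which is a pointed object over $Q$. For a finite set $I$, we put $I_x=I\sqcup\{x\}$.

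\section{Punctured neighbourhoods and connected motivic spaces}\label{punctured}

After recalling the properties of motivic spaces that we use, we compare the sections over $\Gm$ with the sections over the punctured neighbourhood of $0$. The comparison holds for all loop objects. To deloop it we need a local connectedness statement, which occupies the last subsection.

\subsection{Motivic spaces}\;\smallskip

For a scheme $S$, let $\HH(S)$ be the $\infty$-category of $\A^1$-invariant Nisnevich sheaves of spaces on smooth $S$-schemes, and let $\mathrm{L}$ be the localization functor from presheaves. We use the following facts.

\begin{itemize}
\item[(H1)] The functor $\mathrm{L}$ preserves finite products, and $\mathrm{L}(X\times_BA)\simeq\mathrm{L}X\times_BA$ whenever $A,B\in\HH(S)$. Colimits in $\HH(S)$ are stable under base change \cite[Proposition 3.15]{Hoyois}.
\item[(H2)] For $f:S'\to S$, the functor $f^*$ preserves colimits and finite products. Its right adjoint is given by $(f_*F)(V)=F(V\times_SS')$. If $f$ is smooth, $f^*$ is a restriction functor and preserves limits \cite[Section 4.1]{Hoyois}.
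\item[(H3)] Let $i:Z\to S$ be a closed immersion with open complement $U$. Then $i_*$ is fully faithful, and $i_*i^*F\simeq F\sqcup_{F\times U}U$ for every $F\in\HH(S)$ \cite[\S3, Theorem 2.21]{MV}, \cite[Theorem 4.18, Corollary 4.19]{Hoyois}. In particular, $F\simeq i_*i^*F$ if $F|_U$ is terminal.
\item[(H4)] For a smooth $k$-scheme $V$ and a local scheme $S$, the map $V(S)\to\pi_0(\mathrm{L}V)(S)$ is surjective \cite[\S2, Corollary 3.22]{MV}.
\end{itemize}

A motivic space is \textbf{connected} if its Nisnevich stalks are nonempty and connected. A connected object of $\HH(k)$ has a $k$-point, because $\operatorname{Spec}k$ is a local scheme.

\begin{lem}\label{connected}
Let $V$ be an irreducible smooth scheme, covered by open subschemes each of which is the complement of a closed subset of codimension at least $2$ in an affine space. Then $V$ is connected in $\HH(k)$.
\end{lem}

\begin{proof}
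A point of $V$ with values in a local scheme $S$ lies in one of the charts, and any two charts have a common $k$-point. We may thus suppose that $V=\A^N\setminus F$ with $N>0$. Let $\bar F$ be the closure of $F$ in $\PP^N$, let $\kappa$ be the residue field of $S$, and let $a,b\in V(S)$. The lines through $a_\kappa$ or $b_\kappa$ that meet $\bar F_\kappa$ sweep out a proper closed subset. Choose $c\in\A^N(k)$ outside this subset and different from $a_\kappa$ and $b_\kappa$. The projective lines joining $c$ to $a$ and to $b$ are proper over $S$ and avoid $\bar F$ over $\kappa$, so they avoid it over $S$. Hence $a$ and $b$ are $\A^1$-homotopic to $c$ in $V$, and we conclude by (H4).
\end{proof}

\subsection{The punctured neighbourhood of the zero section}\label{line}\;\smallskip

Let $B$ be a smooth scheme. We denote by $\pi:\A^1_B\to B$ the projection, by $i$ the zero section, and by $j:U\to\A^1_B$ its complement. For a pointed object $W\in\HH(B)$, put
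$$F(W)=j_*j^*\pi^*W,$$
so that $\pi_*F(W)$ is the mapping object $W^{\Gm}$. Applying $\pi_*$ to the unit of $(i^*,i_*)$, or equivalently $i^*$ to the counit of $(\pi^*,\pi_*)$, gives a map
\begin{equation}\label{compare}
W^{\Gm}\longrightarrow i^*F(W).
\end{equation}

The functor $i^*$ is not known to preserve fibre products in general. The next lemma is the substitute that we need.

\begin{lem}\label{basechange}
Let $f:\Phi'\to\Phi$ be a map in $\HH(\A^1_B)$ such that $j^*\Phi$ is terminal and $i^*f$ is an equivalence. Then $i^*$ sends every base change of $f$ to an equivalence.
\end{lem}

\begin{proof}
By (H3), we have $\Phi\simeq i_*i^*\Phi'\simeq\Phi'\sqcup_{\Phi'\times U}U$. Let $G\to\Phi$ be any map and let $G'=G\times_\Phi\Phi'$. By (H1),
$$G\simeq G'\sqcup_{G'\times U}(G\times_\Phi U).$$
The functor $i^*$ preserves this pushout, and it sends every object lying over $U$ to the initial object. Therefore $i^*G'\simeq i^*G$.
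\end{proof}

\begin{prop}\label{oneline}
The map \eqref{compare} is an equivalence in each of the following cases:
\begin{enumerate}
\item $W$ is the simplicial loop object $\Omega W_1$ of a pointed object $W_1\in\HH(B)$;
\item $F(W)$ and $W^{\Gm}$ are connected.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $F=F(W_1)$ and $F'=\pi^*\pi_*F$. The functor $\pi^*\pi_*$ preserves limits, and it fixes $\pi^*W_1$ by $\A^1$-invariance. Hence the unit $\pi^*W_1\to F$ factors through $F'$. If $\Phi$ and $\Phi'$ are the fibres of $\pi^*W_1\to F$ and of $\pi^*W_1\to F'$, the map $\Phi'\to\Phi$ is the counit $\pi^*\pi_*\Phi\to\Phi$.

Since $j^*\Phi$ is terminal, $\Phi\simeq i_*i^*\Phi$. Thus $\pi_*\Phi\simeq i^*\Phi$, which means that $i^*\Phi'\to i^*\Phi$ is an equivalence. The fibres of $\Phi'$ and $\Phi$ over the base point of $\pi^*W_1$ are $\Omega F'$ and $\Omega F$, so that
$$\Omega F'\simeq\Omega F\times_\Phi\Phi'.$$
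By lemma \ref{basechange}, $i^*\Omega F'\to i^*\Omega F$ is an equivalence. This is the map \eqref{compare} for $\Omega W_1$.

(2) The map \eqref{compare} is the image under $i^*$ of the map of connected pointed sheaves $\pi^*(W^{\Gm})\to F(W)$. A connected pointed sheaf is the colimit of the \v Cech nerve of its base point, whose terms are the powers of its loop object. Since $i^*$ preserves colimits and finite products, the claim follows from (1) applied to $\Omega W$.
\end{proof}

\subsection{Connectedness along a normal crossings divisor}\;\smallskip

For a pointed object $Y\in\HH(k)$, we call a section \emph{trivial} if it is homotopic to the base point. Nisnevich excision has the following consequence. Let $V'\to V$ be an \'etale map which is an isomorphism over a closed subset $Z\subset V$. Then a section over $V'$ which is trivial outside $Z$ extends to a section over $V$ which is trivial outside $Z$.

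The first lemma is due to Morel \cite[Theorem 6.13]{Morel}. We include a proof, as we do not assume that $k$ is perfect.

\begin{lem}\label{morel}
If $Y\in\HH(k)$ is connected, so is $Y^{\Gm}$.
\end{lem}

\begin{proof}
Choose a base point. Let $K$ be the function field of a smooth variety. A section of $Y$ over $\mathbb{G}_{m,K}$ is trivial at the generic point, hence outside a finite set. It therefore extends to $\A^1_K$, so it comes from $Y(K)$ and is trivial.

Now let $\xi$ be a section of $Y^{\Gm}$ over an irreducible smooth affine scheme $V$ of dimension $n>0$, and let $v\in V$. By the above, $\xi$ is trivial outside a proper closed subset $Z$. We apply Gabber's presentation theorem \cite[Theorem 3.1.1]{CHK}: after shrinking $V$ around $v$, there are an open subset $S\subset\A^{n-1}$ and an \'etale map $\varphi:V\to\A^1_S$, such that $\varphi|_Z$ is a closed immersion, $Z=\varphi^{-1}\varphi(Z)$, and $Z$ is finite over $S$. Then $\xi$ extends to a section over $\A^1_S$ which is trivial outside $Z$, and this section is pulled back from $S$. Near the image of $v$, some constant section of $\A^1_S\to S$ avoids $Z$. Hence $\xi$ is trivial near $v$.
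\end{proof}

\begin{prop}\label{snc}
Let $Y\in\HH(k)$ be connected. Let $S$ be the henselization of a smooth scheme $V$ at a point $v$, and let $t_1,\dots,t_r$ be functions vanishing at $v$ which are part of a system of \'etale coordinates. Then the space $Y(S[1/t_1\cdots t_r])$ is connected.
\end{prop}

\begin{proof}
Choose a base point of $Y$. There is nothing to prove for $r=0$.

\emph{The case $r=1$.} Let $(u_1,\dots,u_{n-1},t)$ be the \'etale coordinates, with $t=t_1$, and let $\xi\in Y(S[1/t])$. After replacing $V$ by an \'etale neighbourhood of $v$, the section $\xi$ is defined on $V[1/t]$. It is generically trivial, so it is trivial on $V[1/f]$ for a nonzero polynomial $f(u,t)$ divisible by $t$. Replace $u_l$ by $u_l-t^{N^l}$ with $N$ large. Then $f$ becomes monic in $t$, up to a scalar.

Let $S_0=\{t=0\}\subset S$. The scheme $S$ is the henselization of $\A^1_{S_0}$ at $(v,0)$, since both are henselizations of \'etale $\A^n$-schemes at points with the same image and the same residue field. The subscheme $\{f=0\}$ of $\A^1_{S_0}$ is finite over $S_0$. Its connected component $Z$ through $(v,0)$ is therefore local and henselian, and it coincides with $\{f=0\}\subset S$. Thus $S\to\A^1_{S_0}$ is a cofiltered limit of \'etale maps which are isomorphisms over $Z$. After inverting $t$, excision extends $\xi$ to $\mathbb{G}_{m,S_0}$. It is trivial by lemma \ref{morel}.

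\emph{A cartesian square.} Use the notation of subsection \ref{line} with $B=\operatorname{Spec}k$, and put $F=F(Y)$. The case $r=1$ shows that $F$ is connected. By lemma \ref{morel} and proposition \ref{oneline}, $Y^{\Gm}\simeq i^*F$. We claim that the square
\begin{center}
\begin{tikzcd}
\pi^*Y\arrow[r]\arrow[d]&F\arrow[d]\\
i_*Y\arrow[r]&i_*i^*F
\end{tikzcd}
\end{center}
is cartesian. As $F$ is connected, it suffices to compare the fibres of the two rows over the base points. Both are terminal over $\Gm$, so they are in the image of $i_*$, and we may compare them after applying $\pi_*$. They then become the fibres of $Y\to Y^{\Gm}$ and of $Y\to i^*F$, which agree.

\emph{The general case.} We argue by induction on $r$, for all $Y$ at once. Let $S'=S[1/t_1\cdots t_{r-1}]$ and $S'_0=\{t_r=0\}\subset S'$. The function $t_r$ makes $S'$ essentially smooth over $\A^1$. Evaluating the square on $S'$ shows that $Y(S')\to Y(S'[1/t_r])$ is a base change of $Y(S'_0)\to Y^{\Gm}(S'_0)$. By induction and lemma \ref{morel}, the latter is a map of connected spaces. Hence the former is surjective on $\pi_0$, and its source is connected by induction.
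\end{proof}

\section{Tubes and their motivic homotopy types}\label{tubes}

We now set up a category in which maps need only be defined near a closed subscheme. The results of the previous section allow us to send a part of this category to $\HH(k)$.

\subsection{The category of tubes}

\begin{defi}
A \textbf{tube} $X=(U,E,Z)$ is a diagram of schemes $U\xrightarrow{j}E\xleftarrow{i}Z$, with $U$ smooth over $k$ and $i$ a closed immersion. A \textbf{shrinking} of $X$ is a tube $(j^{-1}V,V,Z)$, where $V$ is an open neighbourhood of $Z$ in $E$. A morphism $X\to X'$ is a morphism of diagrams from a shrinking of $X$ to $X'$, two of these being identified if they agree on a smaller shrinking. We denote the resulting category by $\Tub$.
\end{defi}

The category $\Tub$ has finite products, computed termwise.

\begin{exmp}
We view a smooth scheme $V$ as the tube $(V,\operatorname{Spec}k,\operatorname{Spec}k)$. A morphism $X\to V$ is then a map to $V$, defined on the part of $U$ lying over some neighbourhood of $Z$. In particular, there is a canonical morphism $X\to U$.
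\end{exmp}

For $Y\in\HH(k)$, with restriction $Y_U$ to $U$, we define the space
$$\Gamma(X,Y)=(i^*j_*Y_U)(Z).$$
For a smooth scheme $V$, we have $\Gamma(V,Y)=Y(V)$.

\begin{lem}\label{gamma}
This formula defines a functor $\Gamma:\Tub^\op\times\HH(k)\to\Spc$, which preserves finite products in the second variable.
\end{lem}

\begin{proof}
Let $\mathbf{D}$ be the category of tubes and morphisms of diagrams. To a functor $S$ from $\mathbf{D}$ to schemes, attach the $\infty$-category of all sections of the cocartesian fibration over $\mathbf{D}^\op$ classified by $X\mapsto\HH(S(X))$. A natural transformation $f$ induces the objectwise functor $f^*$ on sections. Its right adjoint is the objectwise $f_*$, by the dual of \cite[Proposition 7.3.2.6]{HA}. Applying this to
$$\operatorname{Spec}k\leftarrow U\rightarrow E\leftarrow Z\rightarrow\operatorname{Spec}k$$
defines $\Gamma$ on $\mathbf{D}^\op\times\HH(k)$.

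This functor inverts the inclusions of shrinkings, because $j_*$ commutes with restriction to open subsets. These inclusions are monomorphisms, and they are stable under composition and base change. They thus admit a calculus of right fractions, so that $\Tub$ is the localization of $\mathbf{D}$ also as an $\infty$-category \cite[Section 7]{DK}. The last assertion follows from (H2).
\end{proof}

\subsection{Conical tubes}\label{conical}

\begin{defi}
A tube $(U,E,Z)$ is \textbf{conical} if it has the following form. The scheme $Z$ is smooth and is endowed with a simple normal crossings divisor $D$. The scheme $E$ is the total space of a vector bundle $L_1\oplus\dots\oplus L_r\oplus E'$ over $Z$, where the $L_l$ are line bundles, and $i$ is the zero section. Finally, $U$ is the open subscheme of vectors over $Z\setminus D$ whose components in $L_1,\dots,L_r$ are nonzero.
\end{defi}

We allow $r=0$ and $E'=0$. A finite product of conical tubes is conical. Let $\GG\subset\HH(k)$ be the full subcategory of finite products of connected objects and of simplicial loop objects. It contains $\Gm$, which is the loop object of the stack of line bundles.

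\begin{thm}\label{contraction}
For a conical tube $X=(U,E,Z)$ and $Y\in\GG$, the morphism $X\to U$ induces an equivalence
$$Y(U)\xrightarrow{\sim}\Gamma(X,Y).$$
\end{thm}

\begin{proof}
We may suppose that $Y$ is connected or is a loop object. Then $Y^{\Gm}$ is of the same kind, by lemma \ref{morel}. Let $\pi:E\to Z$ be the projection. We prove that
$$\pi_*j_*Y_U\longrightarrow i^*j_*Y_U$$
is an equivalence in $\HH(Z)$, which gives the theorem on global sections. This is local on $Z$, so we may suppose that the bundles are trivial. The object $j_*Y_U$ is pulled back along the projection that forgets $E'$. By $\A^1$-invariance, we may suppose that $E'=0$.

We argue by induction on $r$, the case $r=0$ being clear. Write $E=\A^1_B$ with $B=Z\times\A^{r-1}$, and $U=U'\times\Gm$, with $j':U'\to B$ the inclusion. Put $W=j'_*Y_{U'}$. Then
$$j_*Y_U=F(W),\qquad W^{\Gm}=j'_*(Y^{\Gm})_{U'}.$$
If $Y$ is a loop object, so is $W$. If $Y$ is connected, the two displayed sheaves are connected by proposition \ref{snc}, since a smooth pullback of a simple normal crossings divisor is again one. In both cases, proposition \ref{oneline} identifies the restriction of $j_*Y_U$ to $B\times0$ with its direct image $j'_*(Y^{\Gm})_{U'}$ on $B$. The induction hypothesis for $Y^{\Gm}$ concludes the proof.
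\end{proof}

\begin{defi}
A tube $X=(U,E,Z)$ is \textbf{admissible} if it is either conical or a smooth scheme, and if $U$ belongs to $\GG$.
\end{defi}

For $X$ admissible, the restriction of $\Gamma(X,-)$ to $\GG$ is corepresented by $U$. By lemma \ref{gamma} and the Yoneda lemma, we obtain a functor $h$ from the full subcategory of admissible tubes to $\HH(k)$, with values in $\GG$, characterized by
$$\Map(hX,Y)\simeq\Gamma(X,Y)\qquad(Y\in\GG).$$

\begin{prop}\label{h}
The functor $h$ sends an admissible smooth scheme to its motivic space, and it inverts the morphisms $X\to U$. It preserves finite products of admissible conical tubes.
\end{prop}

\begin{proof}
The first assertion holds by construction. The projections of a product of tubes commute with the morphisms $X\to U$, so the second follows from (H1).
\end{proof}

\section{The motivic little disks operad}\label{operad}

In this section, we fix our conventions on operads and construct $\E_d$ from an operad of tubes. We end with the two cases in which no such operad exists. From now on $d\geq2$, except in proposition \ref{nogo}.

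\subsection{Operads and algebras}\label{operads}\;\smallskip

Our operads are symmetric, are indexed by finite sets, and satisfy $P(\emptyset)=*$. Composing with the nullary operation forgets an input, so that $P$ has an underlying contravariant diagram on finite sets and injections. We write $P(1)$ and $P(1,x)$ for the terms indexed by $\{1\}$ and $\{1,x\}$.

Such operads are the models of a many-sorted algebraic theory $\mathbf{T}$, the opposite of the category of finitely generated free ones. An \textbf{operad in an $\infty$-category} $\mathcal{C}$ with finite products is a functor $\mathbf{T}\to\mathcal{C}$ preserving finite products. For $\mathcal{C}=\Spc$, this is the usual homotopy theory of simplicial operads \cite[Corollary 5.5.9.3]{HTT}. By \cite[Proposition 4.2.4.4]{HTT}, every operad in $\HH(k)$ is therefore represented by a strict operad in presheaves of Kan complexes.

Let $\Tree$ be the category of rooted trees of I. Moerdijk and I. Weiss \cite{MW}. We denote by $\eta$ the tree with one edge and no vertex, and by $\ell(\tau)$ the set of leaves of a tree $\tau$. The nerve of an operad $P$ is the functor on $\Tree^\op$ given by
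$$\mathrm{N}P(\tau)=\prod_{v}P(\mathrm{in}(v)),$$
where $v$ runs over the vertices of $\tau$ and $\mathrm{in}(v)$ is the set of incoming edges.

\begin{defi}\label{algebra}
A \textbf{$P$-algebra} in $\mathcal{C}$ is a functor $A:\Tree^\op\to\mathcal{C}$ with a map $A\to\mathrm{N}P$, such that for every tree $\tau$ the inclusions of the leaves induce an equivalence
$$A(\tau)\xrightarrow{\sim}\mathrm{N}P(\tau)\times A(\eta)^{\ell(\tau)}.$$
Its underlying object is $A(\eta)$. Its structure map $P(I)\times A(\eta)^I\to A(\eta)$ is induced by the root of the corolla with leaves $I$.
\end{defi}

This is the standard dendroidal description of algebras up to coherent homotopy, see \cite{BM}.

\subsection{The operad of infinitely small disks}\;\smallskip

Let $B_I\to(\A^d)^I$ be the Fulton--MacPherson space of $\A^d$. We need the following facts from \cite[Theorem 3, Proposition 4.1]{FM}.
\begin{itemize}
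\item The scheme $B_I$ is the closure of $C_I$ in the fibre product of the blow-ups of the diagonals $\Delta_S$, for $S\subset I$ with $|S|\geq2$. Hence a map from an integral scheme to $(\A^d)^I$ whose image meets $C_I$ lifts uniquely to $B_I$, as soon as the ideals of all the $\Delta_S$ become invertible.
\item The scheme $B_I$ is smooth, and $B_I\setminus C_I$ is a simple normal crossings divisor with components $D_S$. Two components meet only if their index sets are nested or disjoint.
\item For $a\neq b$, the ideal $\mathcal{I}_{ab}$ generated by the coordinates of $z_a-z_b$ is the ideal of $\sum_{S\ni a,b}D_S$.
\end{itemize}
For $|I|\geq2$ and $a\in I$, let $L_a$ be the invertible ideal of $\sum_{S\ni a}D_S$. The sets $S\ni a$ such that $D_S$ passes through a given point form a chain. Therefore $L_a$ is contained in every $\mathcal{I}_{ab}$, and it is locally equal to one of them.

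\begin{defi}
We define a conical tube $\OO(I)=(U_I,E_I,Z_I)$ with $U_I=C_I\times\Gm^I$, whose coordinates are the \textbf{centres} $z_a$ and the \textbf{radii} $r_a$.
\begin{itemize}
\item If $|I|\geq2$, then $E_I$ is the total space of $\bigoplus_aL_a$ over $Z_I=B_I$. The function $r_a$ is the image of the $a$-th component under the inclusion $L_a\subset\mathcal{O}_{B_I}$.
\item If $|I|\leq1$, then $E_I=Z_I=(\A^d\times\A^1)^I$.
\end{itemize}
\end{defi}

\begin{prop}\label{strict}
Formula \eqref{comp} makes $\OO$ an operad in $\Tub$, with unit $(z,r)=(0,1)$.
\end{prop}

\begin{proof}
Let $a\in I$, let $J$ be a finite set, and let $I'=(I\setminus a)\sqcup J$. Formula \eqref{comp} defines regular functions $z'$ and $r'$ on $E_I\times E_J$. Let $\mathcal{J}$ be the ideal of $Z_I\times Z_J$, and let $\mathcal{I}'$ denote the ideals of the differences of the $z'$. For distinct $b,c\in I$ and distinct $p,q\in J$, we have
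\begin{equation}\label{small}
r_b\in\mathcal{J}\mathcal{I}_{bc},\qquad s_p\in\mathcal{J}\mathcal{I}_{pq}.
\end{equation}
Now let $b,c\in I\setminus a$. Since $z'_p-z'_b=(z_a-z_b)+r_aw_p$, Nakayama's lemma and \eqref{small} give an open neighbourhood $V$ of $Z_I\times Z_J$ on which
\begin{equation}\label{ideals}
\mathcal{I}'_{bc}=\mathcal{I}_{bc},\qquad\mathcal{I}'_{pb}=\mathcal{I}_{ab},\qquad\mathcal{I}'_{pq}=r_a\mathcal{I}_{pq}.
\end{equation}

The ideal of a diagonal $\Delta_S$, for $S\subset I'$, is the sum of these ideals over the pairs in $S$. If $S\subset J$, it is $r_a$ times the ideal of the same diagonal on $B_J$. Otherwise it is the ideal of the diagonal of $B_I$ indexed by the image of $S$ in $I$, because $r_a\in\mathcal{I}_{ab}$. In both cases it is invertible, so $z'$ lifts to a map $V\to B_{I'}$. By \eqref{ideals}, $(z',r')$ sends $V\cap(U_I\times U_J)$ into $U_{I'}$. This is all that is needed if $|I'|\leq1$.

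If $|I'|\geq2$, then \eqref{small} and \eqref{ideals} give $r'_e\in\mathcal{J}\mathcal{I}'_{ef}$ for all distinct $e,f\in I'$. Locally, $L_e$ pulls back to one of the ideals $\mathcal{I}'_{ef}$. Hence $r'_e$ is a section of this pullback, and it vanishes on $Z_I\times Z_J$. We have obtained a morphism $\OO(I)\times\OO(J)\to\OO(I')$.

The operad axioms are equalities between maps from integral schemes to separated schemes. They hold generically, since \eqref{comp} is the composition of affine maps.
\end{proof}

\subsection{Removing the radii}\;\smallskip

Let $\MM(I)$ be the conical tube $(\Gm^I,\A^I,\A^I)$. The second half of \eqref{comp} makes $\MM$ an operad. The radii define a map of operads $\OO\to\MM$, and the points $(1,\dots,1)$ define a map $*\to\MM$ from the terminal operad. By lemma \ref{connected}, all these tubes and their finite products are admissible. Proposition \ref{h} shows that $h\OO$ and $h\MM$ are operads in $\HH(k)$.

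\begin{defi}
The \textbf{motivic little disks operad} is the fibre product
$$\E=\E_d=h\OO\times_{h\MM}*.$$
\end{defi}

\begin{thm}\label{existence}
The centres induce equivalences $\E(I)\simeq C_I$, natural with respect to injections of finite sets.
\end{thm}

\begin{proof}
The centres are morphisms of tubes $\OO(I)\to C_I$, natural with respect to injections. They give natural maps $\E(I)\to h\OO(I)\to C_I$. By proposition \ref{h}, the map $h\OO(I)\to h\MM(I)$ is the projection $C_I\times\Gm^I\to\Gm^I$, whose fibre is $C_I$.
\end{proof}

In particular, $\E(1)$ is contractible.

\begin{prop}\label{nogo}
Suppose that $d=1$ or that $k$ is finite. Then the diagram $I\mapsto C_I$ does not underlie an operad in $\HH(k)$.
\end{prop}

\begin{proof}
Suppose that it does. By composing a $k$-point of arity two with itself, we get a $k$-point of the motivic space $C_I$ for every $I$. By (H4), the scheme $C_I$ then has a $k$-point. If $k$ is finite, this is false for $|I|>|k|^d$.

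Let now $d=1$. The quotient $V_I$ of $C_I$ by translations is $\A^1$-equivalent to $C_I$, and the units $z_a-z_b$ embed it in a torus. It is thus an $\A^1$-invariant sheaf of sets, and the operad is an ordinary operad of schemes. Here $V_{\{1\}}$ is a point and $V_{\{1,2\}}=\Gm$. Take $u\in k^\times$ and let $z=u\circ_1u$. Forgetting either of the first two points of $z$ gives $u$, by associativity and the unit axiom. Hence $z_1-z_3=u=z_2-z_3$, which contradicts $z_1\neq z_2$.
\end{proof}

\section{The action on $\PP^1$-loop spaces}\label{loops}

We first recall the collapse maps and express them through the composition of $\E$. This only involves equalities in the homotopy category. In the second subsection we deduce the coherent action.

\subsection{The collapse maps}\;\smallskip

We write a point of $C_{I_x}$ as $(z,y)$, with $z\in C_I$ and $y\in\A^d$. For $a\in I$, let
$$W_a=\{(z,y)\in C_I\times\A^d\mid y\neq z_b\text{ for all }b\neq a\}.$$
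The closed subsets $\{y=z_a\}$ of $C_I\times\A^d$ are disjoint. Zariski excision gives a pointed map
$$e_I:C_I/C_{I_x}\simeq(C_I\times\A^d)/C_{I_x}\simeq\bigvee_{a\in I}W_a/C_{I_x}\longrightarrow\bigvee_{a\in I}T,$$
where the last arrow is given by $y-z_a$ on the summand $a$. For the same reason, $e_I$ and the projection induce an equivalence of pointed objects over $C_I$,
\begin{equation}\label{wedge}
(C_I/C_{I_x})_{C_I}\simeq C_I\times\bigvee_{a\in I}T.
\end{equation}
Let $H\subset\PP^d$ be the hyperplane at infinity, and let $R_I\subset C_I\times\PP^d$ be the complement of the sections $z_a$.

\begin{defi}\label{collapse}
The \textbf{collapse map} $c_I:C_{I+}\wedge T\to\bigvee_IT$ is the composite of
\begin{align*}
C_{I+}\wedge T&\simeq C_{I+}\wedge\PP^d/(\PP^d\setminus0)\simeq C_{I+}\wedge\PP^d/H\\
&\longrightarrow(C_I\times\PP^d)/R_I\simeq(C_I\times\A^d)/C_{I_x}
\end{align*}
with $e_I$. The operation $\mu_I$ of \eqref{mu} is precomposition with $c_I$.
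\end{defi}

Let $K(I)$ be the pair $(\E(I),\E(I_x))$ given by forgetting $x$. By theorem \ref{existence}, it is the pair $(C_I,C_{I_x})$. In particular, the difference $y-z_1$ is an equivalence $\iota:K(1)\to(\A^d,\A^d\setminus0)$, through which we identify the cofibre of $K(1)$ with $T$. The composition of $\E$ gives maps of pairs
\begin{align*}
\lambda_a&:\E(I)\times K(1)\longrightarrow K(I),&(p,q)&\longmapsto p\circ_aq,\\
\rho&:\E(I)\times K(1)\longrightarrow K(I),&(p,q)&\longmapsto q\circ_1p.
\end{align*}
We use the same letters for the induced maps $C_{I+}\wedge T\to C_I/C_{I_x}$.

\begin{prop}\label{leftright}
In the pointed homotopy category:
\begin{enumerate}
\item $e_I\lambda_a$ is the projection to $T$, followed by the inclusion of the summand $a$;
\item $e_I\rho$ is the collapse map $c_I$.
\end{enumerate}
\end{prop}

\begin{proof}
All the tubes and schemes below are admissible, by lemma \ref{connected}. Since $\A^d$ is contractible, a map of pairs $(B,A)\to(\A^d,\A^d\setminus0)$ is the same as a map $A\to\A^d\setminus0$.

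(1) Consider the commutative diagram of tubes
\begin{center}
\begin{tikzcd}[column sep=small]
\OO(I)\times\OO(1,x)\arrow[r]\arrow[d]&\OO(I)\times\OO(1)\times\OO(x)\arrow[r]\arrow[d]&\OO(I)\times\OO(1)\arrow[d]\\
C_{I_x}\arrow[r]&W_a\arrow[r]&C_I.
\end{tikzcd}
\end{center}
The top row is given by the forgetful maps and a projection. The vertical maps substitute into the disk $a$ and keep the centres. The middle one lands in $W_a$, because substituting either of the two disks alone gives a configuration, by proposition \ref{strict}.

Apply $h$ and restrict along $\E\to h\OO$. The second arrow of the top row becomes an equivalence, because $\E(x)$ is contractible. Thus $\lambda_a$ factors through the pair $(W_a,C_{I_x})$, and $e_I\lambda_a$ factors through the summand $a$. The resulting map to $T$ is determined by the composite
$$\E(I)\times\E(1,x)\xrightarrow{\ \circ_a\ }\E(I_x)\longrightarrow\E(a,x)\xrightarrow{\ y-z_a\ }\A^d\setminus0.$$
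By the operad axioms, the first two maps send $(p,q)$ to $p_a\circ q$, where $p_a\in\E(a)$ is obtained from $p$ by forgetting the other inputs. As $\E(a)$ is contractible and contains the unit, the composite is $(p,q)\mapsto\iota(q)$. This proves (1).

\smallskip

(2) Let $X=\OO(I)\times\OO(1,x)$, and put $A=\E(I)\times\E(1,x)$, which maps to $hX$. On $X$, denote by $w$ the centres of the first factor, by $g=(z_1,r_1)$ the disk $1$ of the second factor, and by $z_x$ the centre of the disk $x$. We view $g$ in the group $\Aff=\A^d\rtimes\Gm$ and we put
$$y=g^{-1}(z_x)=(z_x-z_1)/r_1.$$
The centres of the composite operation are $g\cdot(w,y)$. Hence $(g,w,y)$ is a morphism $X\to\Aff\times C_{I_x}$, lying over $(g,w):\OO(I)\times\OO(1)\to\Aff\times C_I$. It follows that $\rho$ factors through the action map $\Aff\times K(I)\to K(I)$.

The component $g$ of this factorization comes from the contractible space $\E(1)$, so it is constant with value the identity. Therefore $\rho$ is identified with the map of pairs
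$$(C_I\times\A^d,A)\longrightarrow(C_I\times\A^d,C_{I_x})$$
which is the identity on the first terms and $(w,y)$ on $A$. For the same reason, $y$ is homotopic to $z_x-z_1$ as a map $A\to\A^d\setminus0$. Thus our identification $(C_I\times\A^d)/A\simeq C_{I+}\wedge T$ is the one induced by $(w,y):A\to C_I\times(\A^d\setminus0)$.

It remains to use that $y$ is close to infinity. As $\PP^d\setminus0$ is a line bundle over $H$, the tubes
\begin{align*}
N&=\big(C_I\times(\PP^d\setminus0),\ B_I\times(\PP^d\setminus0),\ B_I\times H\big),\\
N_0&=\big(C_I\times H,\ B_I\times H,\ B_I\times H\big)
\end{align*}
are conical. Locally on $E_{\{1,x\}}$, we have $z_x-z_1=mv$ and $r_1=mt$, where $m$ generates $\mathcal{I}_{1x}$, the vector $v$ vanishes nowhere, and $t$ is a fibre coordinate. Hence $y=[v:t]$, and $(w,y)$ is a morphism $X\to N$. The sections $w_a$ are closed in $B_I\times\PP^d$ and do not meet $B_I\times H$, so the inclusion also defines a morphism $N\to R_I$. We obtain a diagram
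\begin{center}
\begin{tikzcd}[column sep=small]
(C_I\times\A^d)/A\arrow[dr]&&(C_I\times\PP^d)/R_I\\
&(C_I\times\PP^d)/hN\arrow[ur,"\alpha"]\arrow[dr,"\beta"']&\\
(C_I\times\PP^d)/hN_0\arrow[ur]&&C_{I+}\wedge\PP^d/(\PP^d\setminus0).
\end{tikzcd}
\end{center}
By proposition \ref{h}, $\beta$ is an equivalence and $hN_0\simeq C_I\times H$. The two composites starting at the upper left corner show that $e_I\rho=e_I\alpha\beta^{-1}$, up to the excision equivalences. Those starting at the lower left corner show that $c_I=e_I\alpha\beta^{-1}$.
\end{proof}

\subsection{The coherent action}

\begin{thm}\label{action}
For a pointed object $Y\in\HH(k)$, there is an $\E$-algebra, functorial in $Y$, whose underlying object is $\Omega_TY$ and whose structure maps are the $\mu_I$.
\end{thm}

\begin{proof}
We work with simplicial presheaves on smooth $k$-schemes, with the model structure whose cofibrations and weak equivalences are defined objectwise. Represent $\E$ by a strict operad $P$ in presheaves of Kan complexes, and $Y$ by a pointed fibrant object. Let $\partial:P(I_x)\to P(I)$ forget $x$.

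\smallskip

\emph{Extensions of an operation.} An element $p\in\mathrm{N}P(\tau)$ has a total composite $\bar p\in P(\ell(\tau))$, which is the unit if $\tau=\eta$. A morphism of trees $\alpha:\sigma\to\tau$ determines a subtree $\tau'\subset\tau$ whose leaves are indexed by $\ell(\sigma)$. For $q$ in $P(\ell(\sigma))$ or in $P(\ell(\sigma)_x)$, let $\alpha_p(q)$ be the total composite obtained after substituting $q$ for the part of $p$ carried by $\tau'$. The input $x$ is left free, and if $\tau'$ is a single edge then $q$ is inserted in that edge. The operad axioms give
\begin{equation}\label{subst}
\partial\alpha_p=\alpha_p\partial,\qquad\alpha_p(\overline{\alpha^*p})=\bar p,\qquad(\alpha\beta)_p=\alpha_p\circ\beta_{\alpha^*p}.
\end{equation}

For a map of simplicial presheaves $p:V\to\mathrm{N}P(\tau)$, let $\Ext(p)$ be the presheaf of triples $(v,q,\omega)$, where $v\in V$, $q\in P(\ell(\tau)_x)$, and $\omega$ is a path from $\partial q$ to $\overline{p(v)}$. The projection $\Ext(p)\to V$ is an objectwise Kan fibration, and its formation commutes with base change in $V$. By \eqref{subst}, applying $\alpha_p$ to $q$ and $\omega$ defines maps $\Ext(\alpha^*p)\to\Ext(p)$ over $V$, compatible with composition in $\Tree$.

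\smallskip

\emph{The algebra.} Consider the set of triples $(p,y,\gamma)$ consisting of maps
$$p:V\to\mathrm{N}P(\tau),\qquad y:V\to Y,\qquad\gamma:\Ext(p)\times\Delta^1\to Y,$$
where $\gamma$ is a homotopy from the pullback of $y$ to the base point. As a functor of $V$, it takes colimits to limits, so it is represented by a simplicial presheaf $A(\tau)$. Restricting $\gamma$ along $\Ext(\alpha^*p)\to\Ext(p)$ makes $A$ a functor on $\Tree^\op$. It lies over $\mathrm{N}P$ and is functorial in $Y$.

The map $A(\tau)\to\mathrm{N}P(\tau)$ is a fibration. Indeed, a trivial cofibration $V\to V'$ over $\mathrm{N}P(\tau)$ induces a trivial cofibration on the presheaves $\Ext$. As $Y$ is fibrant, we can extend first $y$ and then $\gamma$.

\smallskip

\emph{The fibres.} Let $S$ be a smooth scheme, $p$ a vertex of $\mathrm{N}P(\tau)(S)$, and $I=\ell(\tau)$. The fibre of $A(\tau)(S)$ over $p$ is the homotopy fibre of $Y(S)\to\Map(\Ext(p),Y)$, that is
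$$\Map_*(S/\Ext(p),Y).$$
By (H1), the motivic localization of $\Ext(p)$ is the base change of $\E(I_x)\to\E(I)$ along $\bar p:S\to\E(I)$. Colimits are stable under base change, so \eqref{wedge} gives an equivalence
\begin{equation}\label{fibre}
S/\Ext(p)\simeq S_+\wedge\bigvee_{a\in I}T.
\end{equation}
For $\tau=\eta$, this is natural in $S$ and shows that $A(\eta)\simeq\Omega_TY$.

For the leaf $\alpha:\eta\to\tau$ labelled $a$, we have $\alpha_p(q)=\bar p\circ_aq$. The induced map $S_+\wedge T\to S/\Ext(p)$ is therefore obtained from $\lambda_a$ by base change along $\bar p$. By proposition \ref{leftright}(1), it is the inclusion of the summand $a$ in \eqref{fibre}. Hence
$$A(\tau)(S)\longrightarrow\mathrm{N}P(\tau)(S)\times A(\eta)(S)^I$$
is an equivalence on the fibres over each $p$, and so is an equivalence. In particular, $A(\tau)$ is a motivic space, and $A$ is an $\E$-algebra.

For the root, we have $\alpha_p(q)=q\circ_1\bar p$. The induced map is the base change of $\rho$, which is the base change of $c_I$ by proposition \ref{leftright}(2). All these identifications are pulled back from the universal ones over $\E(I)$. Thus the structure map of $A$ is precomposition with $c_I$.
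\end{proof}

\section{Realizations}\label{realizations}

Let $\KK$ be $\mathbb{R}$ or $\mathbb{C}$, and fix an embedding $k\subset\KK$. We compute the realization of $hX$ as a topological link, naturally in the tube $X$. The realization of $\E$ can then be compared with the Fulton--MacPherson model of the little disks operad. We treat both fields together, and we put $\mathbb{S}=\{u\in\KK\mid|u|=1\}$ and $m=\dim_\mathbb{R}\KK^d$.

\subsection{The link of a conical tube}\;\smallskip

The realization functor $\RK:\HH(k)\to\Spc$ sends a smooth scheme $V$ to the homotopy type of $V(\KK)$, and it preserves colimits and finite products \cite{DI}. Its right adjoint sends a space $G$ to the sheaf $\underline G:V\mapsto\Map(V(\KK),G)$.

Let $X=(U,E,Z)$ be a conical tube, and let $\widetilde E\to E(\KK)$ be the oriented blow-up of the simple normal crossings divisor $E\setminus U$. If $t_1,\dots,t_n$ are local equations of its components, then locally
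$$\widetilde E=\{(e,\theta)\in E(\KK)\times\mathbb{S}^n\mid t_l(e)=|t_l(e)|\,\theta_l\text{ for all }l\}.$$
It is a manifold with corners whose interior is $U(\KK)$.

\begin{defi}
The \textbf{link} $\Lk(X)$ is the preimage of $Z(\KK)$ in $\widetilde E$.
\end{defi}

A morphism of conical tubes pulls back each boundary equation to a unit times a monomial in the boundary equations. It thus lifts uniquely to the blow-ups near $Z$, and $\Lk$ is a functor preserving finite products. Scaling the fibres of $E$ retracts $\widetilde E$ onto $\Lk(X)$.

\begin{prop}\label{link}
For admissible conical tubes, there is a natural equivalence $\Lk(X)\simeq\RK(hX)$.
\end{prop}

\begin{proof}
For a topological space $M$ over $E(\KK)$ and a smooth $E$-scheme $V$, put
$$\underline G_M(V)=\Map(V(\KK)\times_{E(\KK)}M,G).$$
This presheaf is $\A^1$-invariant. It is a sheaf, because a Nisnevich cover induces a surjective local homeomorphism on $\KK$-points, and such maps satisfy descent \cite{DI}.

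The space $V(\KK)\times_{E(\KK)}\widetilde E$ is a manifold with corners with interior $(V\times_EU)(\KK)$. We therefore have maps
$$j_*\underline G_U\xleftarrow{\ \sim\ }\underline G_{\widetilde E}\longrightarrow\underline G_{\Lk(X)}.$$
The last sheaf is terminal over $E\setminus Z$. By (H3), the composite factors uniquely through $i_*i^*j_*\underline G_U$. On global sections we get a map $\Gamma(X,\underline G)\to\Map(\Lk(X),G)$. The construction applies equally to shrinkings and is natural for morphisms of diagrams, so it is natural on $\Tub$.

For $Y\in\GG$, composing with the unit $Y\to\underline{\RK Y}$ gives a natural map
$$\Map(hX,Y)\longrightarrow\Map(\Lk(X),\RK Y).$$
By the Yoneda lemma, it comes from a natural map $\Lk(X)\to\RK(hX)$. Under $hX\simeq U$, this is the composite $\Lk(X)\subset\widetilde E\simeq U(\KK)$, which is an equivalence.
\end{proof}

\subsection{The complex and real realizations of the operad}\;\smallskip

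Let $\mathsf{F}_m$ be the Fulton--MacPherson operad of $\mathbb{R}^m$. The space $\mathsf{F}_m(I)$ is the closure of the image of the configuration space under the functions
$$\theta_{ef}=\frac{z_e-z_f}{|z_e-z_f|}\in S^{m-1},\qquad\delta_{efg}=\frac{|z_e-z_f|}{|z_e-z_g|}\in[0,\infty].$$
The map from the configuration space to $\mathsf{F}_m(I)$ is a homotopy equivalence. For $p\in\mathsf{F}_m(I)$ and $q\in\mathsf{F}_m(J)$, the coordinates of $p\circ_aq$ are as follows.
\begin{itemize}
\item A coordinate with all its indices in $J$ is that of $q$.
\item A coordinate with at most one index in $J$ is that of $p$, this index being replaced by $a$.
\item If exactly two indices lie in $J$, then $\delta_{efg}$ is $1$, $\infty$ or $0$, according as the index outside $J$ is $e$, $f$ or $g$.
\end{itemize}
The operad $\mathsf{F}_m$ is weakly equivalent to the little $m$-disks operad, by a theorem of P. Salvatore \cite[Proposition 4.9]{Salvatore}. We refer to \cite[Chapter 5]{LV} for these facts.

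\begin{thm}\label{realization}
The operad $\RK\E_d$ is equivalent to the little $m$-disks operad.
\end{thm}

\begin{proof}
In each arity, the square defining $\E$ is the fibre square of a product projection, so $\RK$ preserves it. By proposition \ref{link}, $\RK\E$ is the homotopy fibre of $\Lk(\OO)\to\Lk(\MM)$.

We have $\Lk(\MM(I))=(\mathbb{R}_{\geq0}\times\mathbb{S})^I$, and the phases $r_a/|r_a|$ define an equivalence of operads from $\Lk(\MM)$ to $I\mapsto\mathbb{S}^I$. The composite $\Lk(\OO(I))\to\mathbb{S}^I$ is a trivial bundle, as one sees by rotating the radii. Hence $\RK\E$ is represented by the topological suboperad $P\subset\Lk(\OO)$ on which all the phases equal $1$. For $|I|\geq2$, $P(I)$ is the oriented blow-up of $B_I(\KK)$, a manifold with corners with interior $C_I(\KK)$. For $|I|\leq1$, it is contractible.

Locally on $B_I$, the difference $z_e-z_f$ is a monomial in the boundary equations times a nowhere vanishing vector. Of the two monomials attached to $(e,f)$ and $(e,g)$, one divides the other, because the sets $S\ni e$ that occur form a chain. The functions $\theta$ and $\delta$ therefore extend continuously to the blow-ups of $B_I$ and of $E_I$. They define equivariant maps $P(I)\to\mathsf{F}_m(I)$. These are homotopy equivalences, since for $|I|\geq2$ they are compatible with the maps from $C_I(\KK)$.

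To see that they commute with composition, approach a point of $P(I)\times P(J)$ by interior points of $\widetilde E_I\times\widetilde E_J$. Along such a sequence the centres $w_p$ stay bounded, $r_a/|r_a|$ tends to $1$, and $|r_a|/|z_a-z_b|$ tends to $0$ for every $b\neq a$. By \eqref{comp},
$$z'_p-z'_q=r_a(w_p-w_q),\qquad z'_p-z'_b=(z_a-z_b)+o(|z_a-z_b|).$$
The limits of $\theta(z')$ and $\delta(z')$ are thus given by the three rules above. Hence $P\to\mathsf{F}_m$ is a weak equivalence of operads.
\end{proof}

This completes the proof of theorem \ref{main}.

\end{document}
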